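# Nearly optimal pseudorandom generators for Gaussian polynomial threshold functions of every constant degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d$ we construct an explicit pseudorandom generator for degree-$d$ polynomial threshold functions of $n$ Gaussian variables, with error $\varepsilon$ and seed length $O(d\log n)+\widetilde O_d(\log(1/\varepsilon))$. This is optimal up to a power of $\log\log(1/\varepsilon)$. Such a bound was known only for $d=1$, and for $d\ge3$ no seed length polylogarithmic in $n/\varepsilon$ was known. The main tool is a version of Jones's decomposition of Gaussian polynomials into graded primitive variables whose size is polylogarithmic in the inverse error. We also obtain a generator with polylogarithmic seed length for constant-degree threshold functions on the Boolean cube.

## 1. Introduction

A *$(d,s)$-test* is a function $f=F(\operatorname{sgn}p_1,\dots,\operatorname{sgn}p_s)$, where the $p_i$ are real polynomials of degree at most $d$ and $F:\{-1,0,1\}^s\to\{0,1\}$ is arbitrary. Polynomial threshold functions (PTFs) are tests with $s=1$. A random vector $Y$ *$\varepsilon$-fools* $f$ if $|\mathbb Ef(Y)-\mathbb Ef(X)|\le\varepsilon$. Here $X$ is standard Gaussian, or uniform if the domain is finite.

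Non-explicitly, a vector that $\varepsilon$-fools all degree-$d$ PTFs can be sampled from $O(d\log n+\log(1/\varepsilon))$ random bits, and for fixed $d$ this is optimal. Approaching this bound explicitly has been an open problem since the work of Meka and Zuckerman [MZ13].

### Previous results

The best seed lengths I know of are listed below. See [QYZZ26] for a recent overview.

| Domain | Degree | Seed length | Source |
|---|---|---|---|
| Gaussian | $1$ | $O(\log n+\log\frac1\varepsilon\log\log\frac1\varepsilon)$ | Kothari–Meka [KM15] |
| Gaussian | $2$ | $O(\log^6\frac1\varepsilon\,\log n\,\log\log\frac n\varepsilon)$ | Kane [Kan15] |
| Gaussian | $d$ | $O_{d,c}(\varepsilon^{-c}\log n)$, any $c>0$ | Kane [Kan14] |
| Gaussian | $d$ | $(d/\varepsilon)^{O(1)}\log n$ | [OSTK21, KM22] |
| Boolean | $1$ | $\widetilde O(\log\frac n\varepsilon)$ | Gopalan–Kane–Meka [GKM18] |
| Boolean | $2$ | $O(\log n)+\varepsilon^{-o(1)}$ | Kane–Rao [KR18] |
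| Boolean | $d$ | $O_d(\varepsilon^{-11.1}\log n)$ | Kane [Kan12] |
| Boolean | $d$ | $\exp O\big(\sqrt{d\log n\log\log(n/\varepsilon)}\big)$ | Kabanets–Lu [KL18] |

The recent generators of [CHLLTV26] fool Boolean-valued low-degree polynomials. They do not cover signs of real polynomials.

Kane [Kan15] identifies the obstacle for $d>2$ and leaves it open. It is the size of a decomposition of a polynomial into polynomials with non-degenerate Jacobian. His bound on this size is of Ackermann type [Kan12].

### New results

**Theorem 1.** Fix $d,s\ge1$. For all $n\ge2$ and $0<\varepsilon<1/10$ there is a generator that $\varepsilon$-fools all $(d,s)$-tests on Gaussian space $\mathbb R^n$ and has seed length
$$O(d\log n)+O_{d,s}\!\left(\log\tfrac1\varepsilon\,\big(\log\log\tfrac1\varepsilon\big)^{2d+1}\right).$$
The first implied constant is absolute. The generator runs in time polynomial in $n$ and $\log(1/\varepsilon)$. Its output is a rational vector divided by the square root of a rational number.

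For the second result let $\Sigma=\{0,1\}^b$. A function $\Sigma^R\to\mathbb R$ has *degree at most $d$* if it is a sum of functions that each depend on at most $d$ of the $R$ coordinates. Tests on $\Sigma^R$ are defined as above.

**Theorem 2.** There is an absolute constant $C$ such that, for all $b,d,s\ge1$, $R\ge2$ and $0<\varepsilon<1$, an explicit generator $\varepsilon$-fools all $(d,s)$-tests on $\Sigma^R$ with seed length
$$(C\log R)^d\big(s(b+\log R)+\log\tfrac1\varepsilon\big).$$
In particular, degree-$d$ PTFs on $\{0,1\}^n$ are fooled with seed length $O_d(\log^dn\cdot\log(n/\varepsilon))$.

For fixed $d\ge2$ and $\varepsilon=1/n$, the earlier Boolean bounds are not polylogarithmic. They remain better for constant $\varepsilon$. Theorem 1 is a statement about fixed $d$, and does not supersede [OSTK21, KM22] when $d$ grows.

The structural result behind Theorem 1 is the following.

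**Theorem 3 (regularity with polylogarithmic size).** Fix $d,s$. There is $C$ such that the following holds for all sufficiently large integers $\ell$ and all $n$. Let $p_1,\dots,p_s$ be polynomials on $\mathbb R^n$ of degree at most $d$ with $\mathbb Ep_i(X)^2\le1$. Then there are polynomials $q=(q_1,\dots,q_m)$, with $m\le\ell^C$, and polynomials $h_1,\dots,h_s$ such that:

1. each $q_a$ lies in a single Gaussian chaos of degree $t_a\in[1,d]$, and $\mathbb Eq_a^2=t_a!$;
2. $\|p_i-h_i(q)\|_2\le e^{-\ell}$, and $h_i$ has graded degree at most $d$ when $q_a$ is given grade $t_a$;
3. with probability at least $1-e^{-\ell}$, we have $\big|\sum_a\xi_a\nabla q_a(X)\big|\ge\ell^{-C}|\xi|$ for all $\xi\in\mathbb R^m$.

### Method and credits

Jones [Jon26] splits each asymptotic Gaussian chaos into Wick products of lower-degree elements and their orthogonal complement, the *primitives*. He shows that primitives are characterised by having small flattenings, and that they act as independent graded variables. De and Servedio [DS14] gave an earlier decomposition into polynomials with small flattenings.

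The usual finitary argument makes every flattening small in terms of the total number of variables, which leads to Ackermann-type bounds. We require a grade-$t$ variable to be primitive only in terms of the number of variables of grade *at least $t$*. We also keep it at a constant angle from Wick products of lower-grade variables. These conditions no longer give joint Gaussianity, but we prove that they give a non-degenerate Jacobian. Weakening regularity to get polynomial bounds has algebraic precedents in [LZ24, MW25].

Section 4 uses Theorem 3 to reduce threshold tests to smooth tests. It follows Kane's local linearisation [Kan14], and we later use his geometrically weighted hybrid argument. Section 5 derandomises, for smooth tests, a random projection like that of [GKR18]. Section 6 proves Theorem 2 and is independent of Theorem 3. It combines the recursion of [INW94], degree reduction by Cauchy–Schwarz as in [Vio09], and the Fourier viewpoint of [GKM18]. Section 7 iterates the dimension reduction, as [KM15] does for $d=1$.

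## 2. Conventions

Unless stated otherwise, constants depend only on $d$ and $s$, and $\ell$ is an integer that is large in terms of them. We write $\operatorname{poly}(\ell)$ for a quantity at most $\ell^{O(1)}$. The Euclidean norm of a vector or tensor is $|\cdot|$, the operator norm is $\|\cdot\|$, and the Gaussian $L^t$ norm is $\|\cdot\|_t$. A *$K$-design* is a random vector or matrix whose moments of order at most $K$ are those of a standard Gaussian.

Let $p$ have degree at most $k$, where $k\geq 1$. Hypercontractivity [Jan97] states that $\|p\|_t\le(t-1)^{k/2}\|p\|_2$ for $t\ge2$. Taking $t=\ell$ gives
$$\Pr\big[|p(X)|>\ell^k\|p\|_2\big]\le e^{-2\ell}.\tag{1}$$

Put $\nu=e^{-d\ell}$. The Carbery–Wright inequality [CW01] gives
$$\Pr\big[|p(X)|\le2\nu\big]=O(e^{-\ell})\qquad\text{if }\deg p\le d,\ \|p\|_2=1.\tag{2}$$
For any real random variables $\xi,\xi'$, Chebyshev's inequality gives
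$$\Pr[\operatorname{sgn}\xi\ne\operatorname{sgn}\xi']\le\Pr[|\xi|\le\nu]+\nu^{-2}\,\mathbb E(\xi-\xi')^2.\tag{3}$$
In a Gaussian test we discard zero polynomials and normalise the others to $\|p_i\|_2=1$.

Let $\mathsf T_r=(\mathbb R^n)^{\otimes r}$, and let $\mathsf S_r\subseteq\mathsf T_r$ be the symmetric tensors. We call the tensor factors *legs*. Let $I$ be the linear map that sends the basis tensor indexed by $(i_1,\dots,i_r)$ to the monic Hermite polynomial with leading term $x_{i_1}\cdots x_{i_r}$. Then $I(v)=I(\operatorname{Sym}v)$ and $\|I(v)\|_2=\sqrt{r!}\,|\operatorname{Sym}v|$. For $v\in\mathsf S_r$ and $w\in\mathsf S_t$ we have the standard identities [Jan97]
$$\partial_iI(v)=r\,I(v(i,\cdot)),\qquad I(v)I(w)=\sum_{j\ge0}j!\binom rj\binom tj I(v\otimes_jw),\tag{4}$$
where $\otimes_j$ contracts the first $j$ legs.

## 3. The regularity lemma

Set
$$A=2d(d+1),\qquad m_d=\ell,\qquad m_t=m_{t+1}^{d(2A+4)},\qquad\eta_t=m_t^{-A}.$$
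Thus $\ell=m_d\le\dots\le m_1=\operatorname{poly}(\ell)$.

A *system of height $h\le d$* is a tuple $V$ of subspaces $V_t\subseteq\mathsf S_t$ for $1\le t\le h$. We put $V_t=0$ for $t>h$, and write $V_{<t}$ for the truncation to height $t-1$.

Choose orthonormal bases of the $V_t$. Write their union as $(e_a)$, let $t_a$ be the order (or *grade*) of $e_a$, and put $q_a=I(e_a)$. For a multi-index $\alpha$ let
$$\operatorname{gr}\alpha=\sum_a\alpha_at_a,\qquad q^\alpha=\prod_aq_a^{\alpha_a},\qquad e^\alpha=\operatorname{Sym}\bigotimes_ae_a^{\otimes\alpha_a}.$$
By (4), $q^\alpha-I(e^\alpha)$ has degree less than $\operatorname{gr}\alpha$. Define
$$\mathcal A_k(V)=\operatorname{span}\{q^\alpha:\operatorname{gr}\alpha\le k\},\qquad D_k(V)=\operatorname{span}\{e^\alpha:\operatorname{gr}\alpha=k\}.$$

The system is *regular* if the following hold for every $t$ and every $v\in V_t$.

- **(R1)** $\dim V_t\le m_t$.
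- **(R2)** $|\langle v,x\otimes y\rangle|\le\eta_t|v||x||y|$ for all $0<j<t$, $x\in\mathsf T_j$ and $y\in\mathsf T_{t-j}$.
- **(R3)** $\operatorname{dist}(v,D_t(V_{<t}))\ge|v|/2$.

### 3.1 The geometry of a regular system

Let $V$ be regular, let $r\le d$, and let $E$ be any finite-dimensional Euclidean space. For nonempty $B\subseteq[r]$, let $P_B$ be the orthogonal projection of $\mathsf T_r\otimes E$ that projects the legs in $B$ onto $V_{|B|}$. Let $L_B$ be its range. Define $N_r(V)\subseteq\mathsf T_r$ by
$$\sum_{B\ni1}L_B=N_r(V)\otimes E.$$

**Lemma 4.** Suppose $|B'|\le|B|$, $B\cap B'\ne\emptyset$ and $B'\not\subseteq B$. Let $\Gamma$ be an operator on $\mathsf T_{|B|}$ of rank at most $m_{|B|}$, applied to the legs in $B$. Then $\|\Gamma P_{B'}\|\le\|\Gamma\|/\ell$. In particular, $\|P_BP_{B'}\|\le1/\ell$ whenever $B$ and $B'$ meet and neither contains the other.

*Proof.* Put $t=|B'|$. Take a unit tensor $w$ on the legs $B$ and a unit $e\in V_t$ on the legs $B'$. The set $B\cap B'$ is a nonempty proper subset of $B'$. So by (R2), the contraction of $w$ with $e$ along $B\cap B'$ has Euclidean norm at most $\eta_t$. The operator "tensor with $e$, then contract with $w$" therefore has norm at most $\eta_t$.

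Expand $\Gamma$ by its singular value decomposition, and expand $P_{B'}$ in a basis of $V_t$. There are at most $m_{|B|}m_t\le m_t^2$ terms, and $m_t^2\eta_t\le1/\ell$. The last assertion follows, after taking adjoints if necessary. ∎

The constant in the next lemma does not depend on the dimensions $m_t$. This is what makes polynomial bounds possible.

**Lemma 5.** There is $C=C(d)$ such that the following hold for every regular $V$, all $r,t\le d$ and every $E$.

**(a)** There is a linear map $\Gamma_t:\mathsf T_t\to V_t$ of norm at most $C$ that is the identity on $V_t$ and vanishes on $N_t(V_{<t})$.

**(b)** If $u_B\in L_B$ for each $B\ni1$, then $\sum_B|u_B|\le C\,|\sum_Bu_B|$.

**(c)** For every $Q\in\mathsf S_r\otimes E$,
$$\operatorname{dist}(Q,D_r(V)\otimes E)\le C\operatorname{dist}(Q,N_r(V)\otimes E).$$

*Proof.* We use induction on the height. Height zero is trivial. The constant increases only a bounded number of times.

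**(a)** By (R3), and by (c) for $V_{<t}$, the orthogonal projection $\Pi$ onto $N_t(V_{<t})^\perp$ satisfies $|\Pi v|\ge|v|/(2C)$ on $V_t$. Let $\Gamma_t$ be $\Pi$ followed by the pseudoinverse of $\Pi|_{V_t}$.

**(b)** Put $u=\sum_Bu_B$, $\sigma_t=\sum_{|B|=t}|u_B|$ and $\sigma=\sum_t\sigma_t$. Fix $B\ni1$ of size $t$, and apply $\Gamma_t$ to the legs $B$ of $u$. This fixes $u_B$ and kills $u_{B'}$ for $B'\subsetneq B$. Lemma 4 covers every other $B'$ of size at most $t$. Hence
$$\sigma_t=O\Big(|u|+\sigma/\ell+\sum_{t'>t}\sigma_{t'}\Big).$$
Downward induction on $t$ gives $\sigma=O(|u|+\sigma/\ell)$. Since $\ell$ is large, $\sigma=O(|u|)$.

**(c)** We use a second induction on $r$, for all $E$ at once. For $r=1$ we have $N_1=D_1=V_1$.

Let $r\ge2$. Let $Q'=\sum_{B\ni1}u_B$ be the orthogonal projection of $Q$ onto $N_r(V)\otimes E$, and put $\rho=|Q-Q'|$. The tensor $Q'$ is invariant under every permutation $\pi$ of the legs that fixes leg 1. By (b) its decomposition is unique, so $\pi u_B=u_{\pi B}$. In particular, $u_B$ is symmetric in the legs outside $B$.

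Let $\mathcal B_1$ consist of the sets containing 1 but not 2, and $\mathcal B_2$ of the sets containing 2 but not 1. Put $\mathcal M=\sum_{B'\in\mathcal B_2}L_{B'}$. Exchanging legs 1 and 2 moves $Q'$ by at most $2\rho$, and it fixes $u_B$ when $B\supseteq\{1,2\}$. Therefore
$$\operatorname{dist}\Big(\sum_{B\in\mathcal B_1}u_B,\ \mathcal M\Big)\le2\rho.\tag{5}$$

For $B\in\mathcal B_1$, regard $u_B$ as an element of $\mathsf S_{r-|B|}\otimes E_B$, where $E_B=V_{|B|}\otimes E$ and leg 2 is now the first leg. Let $z_B$ be its component orthogonal to $N_{r-|B|}(V)\otimes E_B$. Then $z_B\in L_B$ and $u_B-z_B\in\mathcal M$.

Let $B'\in\mathcal B_2$. If $B'$ is disjoint from $B$, then $P_{B'}z_B=0$ by construction. Otherwise Lemma 4 applies, since $1\in B\setminus B'$ and $2\in B'\setminus B$. In both cases
$$|P_{B'}z_B|\le|z_B|/\ell.\tag{6}$$

Put $z=\sum_{B\in\mathcal B_1}z_B$. By (5) there is $y=\sum_{B'\in\mathcal B_2}y_{B'}$, with $y_{B'}\in L_{B'}$, such that $|z-y|\le2\rho$. By (6), and by (b) applied at leg 1 and at leg 2,
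$$|\langle z,y\rangle|\le\ell^{-1}\sum_B|z_B|\sum_{B'}|y_{B'}|=O(\ell^{-1})|z||y|\le\tfrac12|z||y|.$$
Thus $|z|\le2\rho+\frac12(|z|+2\rho)$, so $|z|\le6\rho$. By (b), each $|z_B|=O(\rho)$.

The induction on $r$ now shows that $u_B$ is within $O(\rho)$ of $D_{r-|B|}(V)\otimes E_B$. Hence $\operatorname{Sym}u_B$ is within $O(\rho)$ of $D_r(V)\otimes E$. Since $\pi u_B=u_{\pi B}$, this holds for every proper subset $B\ni1$. Also $u_{[r]}\in V_r\otimes E\subseteq D_r(V)\otimes E$. As $|Q-\operatorname{Sym}Q'|\le\rho$, part (c) follows. ∎

**Lemma 6.** Let $V$ be regular and $k\le d$.

- If $w=\sum_{\operatorname{gr}\alpha=k}c_\alpha e^\alpha$, then $|c_\alpha|=O(|w|)$ for all $\alpha$.
- If $g=\sum_{\operatorname{gr}\alpha\le k}c_\alpha q^\alpha$, then $\sum_\alpha|c_\alpha|\le\operatorname{poly}(\ell)\|g\|_2$.

*Proof.* Put $w_a=\sum_\alpha c_\alpha\alpha_ae^{\alpha-1_a}$. Sort the terms of each symmetrisation according to the factor that occupies leg 1. This gives
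$$w=\sum_{B\ni1}\binom{k}{|B|}^{-1}\sum_{a:\,t_a=|B|}(e_a)_B\otimes(w_a)_{[k]\setminus B},$$
where the outer subscripts indicate legs. Lemma 5(b) and orthonormality give $|w_a|=O(|w|)$. The first claim follows by induction on $k$.

For the second claim, apply the first to the degree-$k$ Hermite component of $g$. Subtract the terms with $\operatorname{gr}\alpha=k$ and repeat. There are $\operatorname{poly}(\ell)$ monomials $q^\alpha$, and each has norm $O(1)$ by hypercontractivity. ∎

**Lemma 7.** A regular system satisfies conclusion 3 of Theorem 3.

*Proof.* For $a$ of grade $t$, let $w_a$ be $\Gamma_t^{\mathsf T}e_a$ averaged over the permutations of legs $2,\dots,t$. Then $|w_a|=O(1)$ and $w_a\perp N_t(V_{<t})$. Also $\langle w_a,e_b\rangle=\delta_{ab}$ when $t_b=t$.

Define the vector field $W_a=\big(I(w_a(i,\cdot))/t!\big)_{i\le n}$. For $b$ of grade $u$, (4) gives
$$K_{ab}:=\langle W_a,\nabla q_b\rangle=\frac u{t!}\sum_{j=1}^{\min(t,u)}(j-1)!\binom{t-1}{j-1}\binom{u-1}{j-1}I(w_a\otimes_je_b).$$
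Always $\|K_{ab}\|_2=O(1)$. Suppose $u\le t$. The terms with $j<u$ have norm $O(\eta_u)$ by (R2). The term $j=u$ vanishes if $u<t$, and equals $\delta_{ab}$ if $u=t$.

By (1) and a union bound, the following hold for all $a,b$ with probability at least $1-e^{-\ell}$:
$$|W_a|=O(\ell^d),\qquad|K_{ab}|=O(\ell^{2d}),\qquad|K_{ab}-\delta_{ab}|=O(\ell^{2d}\eta_{t_b})\ \text{ if }t_b\le t_a.$$

Work on this event. Given $\xi$, put $v=\sum_b\xi_b\nabla q_b$ and $x_t=\max_{t_a=t}|\xi_a|$, with $x_t=0$ if $V_t=0$. Let $\beta_u=m_u^{2d+2}$, so that $\eta_u=\beta_u^{-d}$. From $\langle W_a,v\rangle=\sum_bK_{ab}\xi_b$ we obtain
$$x_t\le O(\ell^d)|v|+\frac1{2d}\Big(\sum_{u\le t}\beta_u^{1-d}x_u+\sum_{u>t}\beta_ux_u\Big).$$
Choose $t$ to maximise $\beta_1\cdots\beta_t\,x_t$. Then $x_u\le x_t/\beta_u$ for $u>t$, and $x_u\le\beta_u^{d-1}x_t$ for $u\le t$. So each of the $d$ terms in parentheses is at most $x_t$. It follows that $x_t=O(\ell^d)|v|$, and hence $|\xi|\le\operatorname{poly}(\ell)|v|$. ∎

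### 3.2 Constructing a regular system

Put $\epsilon_r=e^{-(d+2-r)\ell}$. For $t\le r$ put $g_{t,r}=\prod_{t<u\le r}m_u^{2A+4}-1$, so that $g_{r,r}=0$.

**Lemma 8.** Let $U$ be a system of height $r$ with $\dim U_t+g_{t,r}\le m_t$ for all $t\le r$. There is a regular system $V$ of height $r$ such that, for all $t\le r$ and $u\in U_t$,
$$\dim V_t\le\dim U_t+g_{t,r},\qquad\operatorname{dist}_{L^2}\big(I(u),\mathcal A_t(V)\big)\le\epsilon_r|u|.$$

*Proof.* We use induction on $r$, the case $r=0$ being empty. We maintain a regular system $V'$ of height $r-1$, a linear map $\mathcal R:U_r\to\mathsf S_r$ of norm at most 1, and an error $\zeta$, such that
$$\begin{aligned}\operatorname{dist}(I(u-\mathcal Ru),\mathcal A_r(V'))&\le\zeta|u|&&(u\in U_r),\\ \operatorname{dist}(I(u),\mathcal A_t(V'))&\le\zeta|u|&&(u\in U_t,\ t<r).\end{aligned}\tag{7}$$
Initially $\mathcal R$ is the inclusion, $V'$ comes from the induction hypothesis applied to $U_{<r}$, and $\zeta=\epsilon_{r-1}$.

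*One round.* Let $\theta=\epsilon_r/(2\sqrt{r!})$. Let $V_r$ be the span of the left singular vectors of $\mathcal R$ with singular value at least $\theta$. If $V=(V',V_r)$ is regular, stop.

Otherwise (R2) or (R3) fails for some unit $v\in V_r$. So there is a unit $w\in\mathsf S_r$ with $|\langle v,w\rangle|\ge\eta_r$, of one of two kinds:

- $w=c\operatorname{Sym}(x\otimes y)$, where $x,y$ are symmetric unit tensors of positive order and $|c|\le1/\eta_r$;
- $w=\sum_\alpha c_\alpha e^\alpha\in D_r(V')$, where $c_\alpha=O(1)$ by Lemma 6.

Let $g=c\,I(x)I(y)$ in the first case, and $g=\sum_\alpha c_\alpha q^\alpha$ in the second. Then $I(w)-g$ has degree less than $r$ and norm $\operatorname{poly}(\ell)$.

Adjoin to $V'$ the tensors of the nonconstant Hermite components of $I(w)-g$. In the first case also adjoin $x$ and $y$. This adds at most three dimensions in each grade. Call the resulting system $U'$, and apply the induction hypothesis to it to get a regular system $V''$. Replace $V'$ by $V''$, and replace $\mathcal R$ by $(1-ww^{\mathsf T})\mathcal R$.

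*Number of rounds.* Let $\sigma_i$ and $v_i$ be the singular values and left singular vectors of $\mathcal R$. By the matrix determinant lemma, a round multiplies $\det(1+\theta^{-2}\mathcal R^{\mathsf T}\mathcal R)$ by
$$1-\sum_i\frac{\sigma_i^2}{\theta^2+\sigma_i^2}\langle w,v_i\rangle^2\le1-\eta_r^2/2.$$
This determinant is initially at most $(1+\theta^{-2})^{m_r}$ and is always at least 1. So there are $O(\ell\,m_r^{2A+1})$ rounds, and at most $m_r^{2A+3}$ uses of the induction hypothesis.

*Dimensions.* In grade $t<r$, the total growth in dimension is at most
$$m_r^{2A+3}(g_{t,r-1}+3)\le g_{t,r}.$$
This count also verifies the dimension assumption each time the induction hypothesis is used. Clearly $\dim V_r\le\dim U_r$.

*Errors.* Consider a product $\prod_jI(u_j)$ of total grade at most $k\le r$, where the $u_j$ are unit tensors in $U'$. Replace each factor by its approximant from $V''$. By Hölder's inequality and hypercontractivity, the product is within $O(\epsilon_{r-1})$ of $\mathcal A_k(V'')$.

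By construction, $I(w)$ is a combination of such products whose coefficients have absolute sum $\operatorname{poly}(\ell)$. By Lemma 6, the same is true of the approximants in (7) for unit $u$, as long as $\zeta\le1$. The update adds $\langle w,\mathcal Ru\rangle w$ to $u-\mathcal Ru$. So (7) persists with $\zeta$ increased by $\operatorname{poly}(\ell)\epsilon_{r-1}$ in each round. Hence $\zeta\le\operatorname{poly}(\ell)\epsilon_{r-1}\le\epsilon_r/2$ throughout.

When we stop, $\mathcal Ru$ is within $\theta|u|$ of $V_r$. Together with (7), this proves the lemma. ∎

**Proof of Theorem 3.** Let $U_t$ be spanned by the tensors of the degree-$t$ Hermite components of $p_1,\dots,p_s$. Our parameters satisfy $s+g_{t,d}\le m_t$. Apply Lemma 8 with $r=d$, which gives error $O(e^{-2\ell})$. Then apply Lemma 7. ∎

## 4. From smooth tests to threshold tests

A *$(K,\Lambda)$-smooth test* is a function $\psi=H(r_1,\dots,r_N)$, with $N$ arbitrary, such that:

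- the $r_i$ are polynomials of degree at most $d$, and $\sum_i\|r_i\|_2\le\Lambda$;
- $H\in C^K(\mathbb R^N)$, and $|\partial^\alpha H|\le1$ for all $0\le|\alpha|\le K$.

**Proposition 9.** There is $\delta_0=\ell^{-O(1)}$ with the following property. Let $Y$ be a $2d$-design, independent of $X$, that $6e^{-\ell}$-fools all $(\ell,1)$-smooth tests. Then for $0\le\delta\le\delta_0$, the vector $Z=\sqrt{1-\delta^2}\,X+\delta Y$ fools all $(d,s)$-tests with error $O(e^{-\ell})$.

We first prove a lemma in dimension $m\le\operatorname{poly}(\ell)$. Let $P_c:\mathbb C^m\to\mathbb C^m$ be the polynomial map of degree at most $d$ whose vector of monomial coefficients is $c\in\mathbb C^N$. Here $N\le\operatorname{poly}(\ell)$.

**Lemma 10.** There is $\kappa=\ell^{-O(1)}$ with the following property. For measurable $h:\mathbb R^m\to[0,1]$ and real $c$, put $\Phi(c)=\mathbb E\,h(z+P_c(z))$, where $z$ is standard Gaussian. Then there is a holomorphic function $\widetilde\Phi$ on $\{|c|_\infty<\kappa\}$ with $|\widetilde\Phi|\le2$ that, at real points, is real and within $e^{-\ell}$ of $\Phi$.

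*Proof.* Let $\varrho=\sqrt m+\sqrt{2\ell}+1$ and $\tau=1/(10(m+\varrho))$. Choose $\kappa$ so that $|P_c(z)|\le\tau$ and $\|DP_c(z)\|\le\tau$ for all complex $z,c$ with $|z|\le\varrho+1$ and $|c|_\infty<\kappa$.

For real $w$ with $|w|\le\varrho$, the map $z\mapsto w-P_c(z)$ is a contraction of that complex ball. Its fixed point $z(w,c)$ is holomorphic in $c$, is real for real $c$, and is within $\tau$ of $w$. With $\phi(z)=(2\pi)^{-m/2}\exp(-\sum_i z_i^2/2)$, set
$$\widetilde\Phi(c)=\int_{|w|\le\varrho}h(w)\,\frac{\phi(z(w,c))}{\det\big(1+DP_c(z(w,c))\big)}\,dw.$$
The fraction has modulus at most $e^{\varrho\tau+\tau^2/2}(1-\tau)^{-m}\phi(w)\le2\phi(w)$. So $\widetilde\Phi$ is holomorphic and bounded by 2.

For real $c$, a change of variables shows that $\widetilde\Phi(c)$ is the Gaussian integral of $h(z+P_c(z))$ over a set containing $\{|z|\le\varrho-1\}$. The complement of this ball has measure at most $e^{-\ell}$. ∎

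**Proof of Proposition 9.** Apply Theorem 3 to the polynomials of the test, with $2d\ell$ in place of $\ell$. We claim that for every measurable $h:\mathbb R^m\to[0,1]$,
$$|\mathbb Eh(q(Z))-\mathbb Eh(q(X))|=O(e^{-\ell}).\tag{8}$$

*Local linearisation.* Let $\beta$ be a small inverse power of $\ell$, chosen below, and put $\delta_0=\beta^2$. Write $Z=\lambda X_0+\beta X_1+\delta Y$, where $X_0,X_1$ are independent Gaussians and $\lambda=\sqrt{1-\beta^2-\delta^2}$. Define $\mathcal E$ by
$$q(\lambda X_0+\beta X_1+\delta y)=q(X_0)+\beta\,Dq(X_0)X_1+\mathcal E(X_0,X_1,y).$$
Let $f_0,f_1,f_2$ be the standard basis of $\mathbb R^3$, and let $t=t_a$. As a polynomial in $3n$ variables, $\mathcal E_a$ has Hermite tensor
$$\big[(\lambda f_0+\beta f_1+\delta f_2)^{\otimes t}-f_0^{\otimes t}-t\beta\operatorname{Sym}(f_1\otimes f_0^{\otimes(t-1)})\big]\otimes e_a.$$
Therefore $\|\mathcal E_a\|_2=O(\beta^2)$.

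Outside an event of probability $e^{-\ell}$, the point $X_0$ satisfies conclusion 3 of Theorem 3. For such $X_0$ write $X_1=\iota z+X_1'$. Here $\iota$ is an isometry from $\mathbb R^m$ onto the row space of $Dq(X_0)$, and $X_1'$ is orthogonal to that space. Then $z$ is standard Gaussian and independent of $\omega=(X_0,X_1')$. The matrix $J=Dq(X_0)\iota$ satisfies $\|J^{-1}\|\le\operatorname{poly}(\ell)$. For fixed $\omega$ we have
$$q(\lambda X_0+\beta X_1+\delta y)=q(X_0)+\beta J\big(z+P_{c(y)}(z)\big),\qquad P_{c(y)}(z)=\beta^{-1}J^{-1}\mathcal E.$$
Each coefficient $c_i(y)$ is a polynomial in $y$ of degree at most $d$.

For Gaussian $y$, Jensen's inequality and hypercontractivity give
$$\mathbb E_\omega(\mathbb E_{z,y}\mathcal E_a^2)^{\ell/2}\le\mathbb E|\mathcal E_a|^\ell\le\big(O(\ell^{d/2}\beta^2)\big)^\ell.$$
By Markov's inequality, all $\omega$ outside a set of probability $O(e^{-\ell})$ satisfy $\mathbb E_{z,y}|\mathcal E|^2\le\operatorname{poly}(\ell)\beta^4$. Passing from the Hermite basis to the monomial basis in $z$ costs a factor $\operatorname{poly}(m)$. So for these $\omega$,
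$$\sum_i\|c_i\|_2\le\operatorname{poly}(\ell)\,\beta,\tag{9}$$
where the exponent does not depend on the choice of $\beta$.

*Reduction to smooth tests.* Fix such an $\omega$. Apply Lemma 10 to $w\mapsto h(q(X_0)+\beta Jw)$. The conditional expectation of $h(q(Z))$ is then $\mathbb E\,\Phi(c(Y))$.

Choose $\chi:\mathbb R^N\to[0,1]$ that equals 1 on $\{|c|_\infty\le\kappa/4\}$, is supported in $\{|c|_\infty\le\kappa/2\}$, and satisfies $|\partial^\alpha\chi|\le(C\ell/\kappa)^{|\alpha|}$ for $|\alpha|\le\ell$. A product of one-dimensional cutoffs works. Each is the indicator of an interval convolved with $\ell+1$ uniform densities of width $\kappa/(4\ell+4)$.

By Cauchy's estimates and the Leibniz rule, $\chi\widetilde\Phi/2$ satisfies the same derivative bounds with a larger $C$. By (9), we can choose $\beta=\ell^{-O(1)}$ so that both $(\chi\widetilde\Phi/2)\circ c$ and $(1-\chi)\circ c$ are $(\ell,1)$-smooth tests, after rescaling their arguments. By (1), we can also ensure $\mathbb E(1-\chi)(c(X))\le e^{-\ell}$.

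Everywhere on $\mathbb R^N$ we have
$$|\Phi-\chi\widetilde\Phi|\le e^{-\ell}+(1-\chi).$$
Since $Y$ fools both smooth tests, $|\mathbb E\Phi(c(Y))-\mathbb E\Phi(c(X))|=O(e^{-\ell})$. Averaging over $\omega$ proves (8).

*Signs.* Put $\tilde p_i=h_i(q)$. Since $Z$ is a $2d$-design, $p_i-\tilde p_i$ has second moment at most $\nu^4$ under both $X$ and $Z$. By (2), $\Pr[|\tilde p_i(X)|\le\nu]=O(e^{-\ell})$. By (8), the same holds for $Z$. So by (3), replacing each $p_i$ by $\tilde p_i$ changes the test with probability $O(e^{-\ell})$ under either law. The modified test is a function of $q$, so (8) applies to it. ∎

## 5. A derandomised projection for smooth tests

**Proposition 11.** Let $k\geq1$ and $T$ be integers, and let $\Lambda\ge1$. Suppose $T\ge(24k)^{4d}\Lambda^4$. Let the $n\times T^5$ matrix $G$ be a $24dk$-design, and let $\theta$ be an independent uniform unit vector in $\mathbb R^{T^5}$. Then $G\theta$ is a $24dk$-design, and it $6T^{-k}$-fools all $(12k,\Lambda)$-smooth tests.

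*Proof.* The design property holds for each fixed $\theta$. Put $K=12k$, and let $\psi=H(r)$ be the test.

Split $G$ and $\theta$ into $T$ blocks of width $T^4$, so that $G\theta=\sum_j\rho_jG_j\theta_j$. The $\theta_j$ are independent uniform unit vectors, independent of the block lengths $\rho_j$, and $\sum_j\rho_j^2=1$. We use the standard bound
$$\Pr\big[\chi^2_L\notin[L/2,2L]\big]\le2e^{-L/16}.\tag{10}$$
It shows that $\max_j\rho_j^2\le4/T$ except with probability at most $T^{-k}$. The exception costs at most $2T^{-k}$. Fix such $\rho_j$.

Given $G$, let $\mu_j$ be the law of $G_j\theta_j$. Let $\gamma$ be Gaussian measure, and put $\Delta_j=\mu_j-\gamma$. Expand $\bigotimes_j(\gamma+\Delta_j)$, and group the terms with at least $k$ factors $\Delta_j$ according to their first $k$ such factors. This gives
$$\bigotimes_j\mu_j=\gamma^{\otimes T}+\sum_{1\le|S|\le k}\Delta_S\otimes\pi_S,\qquad\Delta_S=\bigotimes_{j\in S}\Delta_j.$$
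Here $\pi_S$ is a product measure on the coordinates outside $S$. If $|S|<k$, all its factors are $\gamma$. If $|S|=k$, its factors are $\mu_j$ for $j>\max S$ and $\gamma$ otherwise. There are at most $T^k$ sets $S$.

We integrate $\psi(\sum_j\rho_jy_j)$ against this identity and average over $G$. The first term gives $\mathbb E\psi(X)$.

Fix $S$. Let $\bar r_i$ be the Gaussian average of $r_i(\sum_j\rho_jy_j)$ over $(y_j)_{j\in S}$, and put $u_i=r_i(\sum_j\rho_jy_j)-\bar r_i$. The Hermite expansion gives $\|u_i\|_2^2\le d\,\|r_i\|_2^2\sum_{j\in S}\rho_j^2$. Hence
$$\sum_i\|u_i\|_{2K}\le(2K)^{d/2}\sqrt{4dk/T}\,\Lambda\le T^{-1/4}.\tag{11}$$
By Taylor's theorem,
$$H(\bar r+u)=\sum_{|\alpha|<K}\partial^\alpha H(\bar r)\frac{u^\alpha}{\alpha!}+\mathrm{Rem},\qquad|\mathrm{Rem}|\le\Big(\sum_i|u_i|\Big)^K.$$

*Remainders.* The measure $\Delta_S\otimes\pi_S$ is a signed sum of at most $2^k$ probability measures. After averaging over $G$, each of them is a $2dK$-design. Since $K$ is even, Minkowski's inequality and (11) bound each integral of $|\mathrm{Rem}|$ by $T^{-K/4}$. The total over all $S$ is at most $T^k2^kT^{-3k}\le T^{-k}$.

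*Main terms with $|S|<k$.* The variables outside $S$ are independent of $G$, so fix them. Then $\int u^\alpha\,d\Delta_S$ is a polynomial in $G$ of degree at most $dK$. Its mean is zero for Gaussian $G$, and so it is zero for our $G$.

*Main terms with $|S|=k$.* The factor $\partial^\alpha H(\bar r)$ is bounded by 1 and does not depend on $(y_j)_{j\in S}$. It therefore suffices to bound
$$\mathbb E_G\int\Big(\int u^\alpha\,d\Delta_S\Big)^2d\pi_S.\tag{12}$$
This is the mean of a polynomial in $G$ of degree at most $2dK$. So we may take $G$ to be Gaussian, which makes the blocks independent.

For a polynomial $P$ with Hermite components $P_l$, and an independent copy $\theta_j'$ of $\theta_j$,
$$\mathbb E_{G_j}\Big(\int P\,d\Delta_j\Big)^2=\sum_{l\ge1}\mathbb E\langle\theta_j,\theta_j'\rangle^l\,\|P_l\|_2^2\le T^{-4}\|P\|_2^2.$$
Indeed, the odd moments of $\langle\theta_j,\theta_j'\rangle$ vanish, and the even ones are at most the second moment $T^{-4}$. Operator norms multiply under tensor products, so (12) is at most $T^{-4k}\|u^\alpha\|_2^2$.

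By Hölder's inequality and (11), $\sum_{|\alpha|<K}\|u^\alpha\|_2/\alpha!\le e$. These terms therefore contribute at most $T^k\cdot eT^{-2k}$. The total error is at most $(2+1+e)T^{-k}\le 6T^{-k}$. ∎

We also need to sample designs cheaply. The constants in the next lemma are absolute.

**Lemma 12.** For $N,K\ge2$, an explicit distribution on $\mathbb Q^N$ with seed length $O(K\log(NK)+\ell)$ is within total variation distance $e^{-\ell}$ of a $K$-design.

*Proof.* Let $b=\lceil C(K\log(NK)+\ell)\rceil$. Rounding Gaussian quantiles gives a nondecreasing map $\varphi:\{0,\dots,2^b-1\}\to\mathbb Q\cap[-b,b]$. Its value at a uniform point is within Kolmogorov distance $O(2^{-b})$ of a Gaussian. Apply $\varphi$ to each of the $N$ blocks of a $2^{-b}$-biased string of $Nb$ bits. Such a string has seed length $O(b)$ [NN93]. Call the resulting law $\mu$.

With truly uniform bits, every moment of order at most $K$ would be within $2^{-b}b^{O(K)}$ of its Gaussian value. This follows by integrating the difference of the distribution functions in each coordinate.

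Comparing a $b$-bit integer with a constant is a decision list of length $b$, so it has Fourier $\ell_1$ norm at most $b+1$. Since $\varphi$ is monotone and bounded by $b$, its Fourier $\ell_1$ norm is $O(b^2)$. This norm is submultiplicative. So using biased bits changes each of these moments by at most $2^{-b}b^{O(K)}$.

Let $\mathbf h(x)$ be the vector of orthonormal Hermite polynomials of degrees $1,\dots,K$. For large $C$ we obtain
$$|\mathbb E_\mu\mathbf h|\le2^{-b}(Nb)^{O(K)}<e^{-\ell}3^{-K}/2.$$

For a unit vector $c$, the polynomial $P=\langle c,\mathbf h\rangle$ has mean zero. Also $1\le\|P\|_1^{2/3}\|P\|_4^{4/3}$, so hypercontractivity gives $\sup P\ge\|P\|_1/2\ge3^{-K}/2$. By separation, the convex hull of $\mathbf h(\mathbb R^N)$ contains the open ball of radius $3^{-K}/2$ about the origin.

Hence some probability measure $\mu'$ has $\mathbb E_{\mu'}\mathbf h=-(e^\ell-1)\mathbb E_\mu\mathbf h$. The mixture $(1-e^{-\ell})\mu+e^{-\ell}\mu'$ is a $K$-design. ∎

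## 6. Recycling seeds: proof of Theorem 2

Constants in this section are absolute. By padding, assume $R=2^h$. A *degree-$d$ phase* is a function $e^{ip}$, where $p:\Sigma^R\to\mathbb R$ has degree at most $d$. This class is closed under fixing coordinates and under shifts $x\mapsto x\oplus a$.

**Fooling phases.** We show by induction on $d$ that degree-$d$ phases on at most $2^h$ coordinates can be $2^{-k}$-fooled with seed length
$$S_d(k)\le(Ch)^d(b+h+k).$$
For $d=0$ no seed is needed.

Let $d\ge1$ and $\lambda=2^{-k-h-2}$. Let $\mathcal G_j'$ be a generator that $\lambda^2$-fools degree-$(d-1)$ phases on $\Sigma^{2^j}$. Let $\mathcal G_0$ be the identity on $\Sigma$, and define
$$\mathcal G_{j+1}=\big(\mathcal G_j(u),\ \mathcal G_j(v)\oplus\mathcal G_j'(t)\big).$$
Here $t$ is a fresh seed, and $(u,v)$ is a random edge of an expander on the seeds of $\mathcal G_j$. We take an expander of degree $\lambda^{-O(1)}$ whose nontrivial normalised eigenvalues have modulus at most $\lambda$. Powers of explicit constant-degree expanders have these parameters [HLW06].

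Let $\Delta$ be the expander's transition matrix minus the uniform transition matrix. Then $\|\Delta\|\le\lambda$, and each row of $\Delta$ has absolute sum at most 2.

Let $\phi(x,y)$ be a degree-$d$ phase on $\Sigma^{2^j}\times\Sigma^{2^j}$, and write $x_u=\mathcal G_j(u)$. The difference between using an expander edge and using independent $u,v$ is
$$\mathcal D=\mathbb E_{v,t}\sum_u\Delta(v,u)\,\phi(x_u,y),\qquad y=x_v\oplus\mathcal G_j'(t).$$
By Cauchy–Schwarz,
$$|\mathcal D|^2\le\mathbb E_v\sum_{u,u'}\Delta(v,u)\Delta(v,u')\ \mathbb E_t\big[\phi(x_u,y)\overline{\phi(x_{u'},y)}\big].$$
In the bracket, the terms of the exponent that depend only on $y$ cancel. Every other term involves at most $d-1$ coordinates of $y$. So the bracket is a degree-$(d-1)$ phase in $y$. We may therefore replace $y$ by an independent uniform string, at total cost at most $4\lambda^2$:
$$|\mathcal D|^2\le4\lambda^2+\mathbb E_y\mathbb E_v\Big|\sum_u\Delta(v,u)\phi(x_u,y)\Big|^2\le5\lambda^2.$$

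When $u$ and $v$ are independent, the two halves can be replaced by uniform strings one at a time. So the errors satisfy $\varepsilon_{j+1}\le2\varepsilon_j+3\lambda$ and $\varepsilon_0=0$. Hence $\varepsilon_h\le2^{-k}$. The seed length satisfies
$$S_d(k)\le b+O(h(k+h))+h\,S_{d-1}(2k+2h+4),$$
which gives the claimed bound.

**Fooling tests.** A degree-$d$ function $p$ is a linear form in $N\le(R2^b+1)^d$ indicator functions. After scaling, its sign pattern is a feasible system of constraints $p(x)\ge1$, $p(x)=0$ or $p(x)\le-1$ on the $N$ coefficients. Apply Cramer's rule to a basic solution and clear denominators. This realises the same signs by an integer-valued degree-$d$ function bounded by $W=2^{O(N\log N)}$.

The indicator of an interval in $\mathbb Z/(2W+1)$ has Fourier $\ell_1$ norm $O(\log W)=O(N^2)$. A $(d,s)$-test is a sum of at most $3^s$ products of $s$ such indicators, evaluated at the $p_i$. It is therefore a linear combination of degree-$d$ phases whose coefficients have absolute sum at most $(CN^2)^s$.

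Taking $k=\log(1/\varepsilon)+O(sd(b+\log R))$ proves Theorem 2. ∎

## 7. The Gaussian generator

A test is *conic* if $f(cx)=f(x)$ for all $c>0$.

**Proposition 13 (dimension reduction).** There is a constant $C_0$ with the following property. Suppose $\ell^{C_0}\le n\le e^{O(\ell)}$. Then there is an explicit random matrix $M\in\mathbb Q^{n\times n'}$, with $n'\le n^{3/4}$ and seed length $O(\ell\log^d\ell)$, such that $Mg$ fools all conic $(d,s)$-tests with error $\operatorname{poly}(\ell)e^{-\ell}$. Here $g$ is an independent standard Gaussian in $\mathbb R^{n'}$.

*Proof.* With $\delta_0$ from Proposition 9, set
$$T=\lfloor n^{1/10}\rfloor,\quad k=\lceil\ell/\ln T\rceil,\quad R_0=\lceil8/\delta_0^2\rceil,\quad R=2d\ell R_0,\quad a_t=(1-1/R_0)^t.$$
For large $C_0$ we have $12k\le\ell$, $T\ge(24k)^{4d}$ and $n':=RT^5\le n^{3/4}$. Let
$$M=[\,a_1G_1\mid\dots\mid a_RG_R\,],$$
where each $G_t$ is an $n\times T^5$ matrix. Split $g=(g_1,\dots,g_R)$ accordingly.

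*Independent exact designs.* First suppose the $G_t$ are independent $24dk$-designs. The vectors $Y_t=G_tg_t/|g_t|$ are independent of each other and of the lengths $|g_t|$. By Proposition 11, each satisfies the hypotheses of Proposition 9.

Put $b_t=a_t|g_t|/T^{5/2}$ for $t\le R$, and $b_t=a_t$ for $t>R$. By (10), $b_t^2/a_t^2\in[1/2,2]$ for all $t$, except with probability at most $e^{-\ell}$. Fix such lengths, and put $\sigma_t^2=\sum_{j\ge t}b_j^2$. Then
$$b_t^2/\sigma_t^2\le8/R_0\le\delta_0^2,\qquad\zeta:=\sigma_{R+1}/\sigma_1\le2\nu^2.$$

Consider the hybrids
$$Z_t=\sigma_1^{-1}\Big(\sum_{j\le t}b_jY_j+\sigma_{t+1}X\Big),\qquad Z_0=X.$$
Tests are closed under affine substitutions. So after conditioning on $Y_1,\dots,Y_{t-1}$, Proposition 9 with $\delta=b_t/\sigma_t$ compares $Z_t$ with $Z_{t-1}$. It follows that $Z_R$ fools all $(d,s)$-tests with error $O(Re^{-\ell})$.

Write $Z_R=\sqrt{1-\zeta^2}\,Z+\zeta X$. The vector $Z$ is a $2d$-design and is a positive multiple of $Mg$. Let $p$ have degree at most $d$ and $\|p\|_2=1$. The second moment of $p(Z)-p(Z_R)$ can be computed as if $Z$ were Gaussian, and so it is at most $2d\zeta^2$. Also
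$$\Pr[|p(Z_R)|\le\nu]=O(Re^{-\ell}),$$
by (2) and because $Z_R$ fools the thresholds of $p\pm\nu$. By (3), $Z$ fools all $(d,s)$-tests with error $O(Re^{-\ell})$. For conic $f$ we have $f(Z)=f(Mg)$.

*Reducing the seed.* Sample each $G_t$ by Lemma 12 instead. This adds error at most $Re^{-\ell}$. Each $G_t$ uses $b=O(k\log n+\ell)=O(\ell)$ bits.

Now fix $g$. Then $Mg$ is a sum of $R$ vectors, each depending on just one of the $R$ seeds. So a degree-$d$ polynomial in $Mg$ has degree at most $d$ as a function on $(\{0,1\}^b)^R$. Thus $f(Mg)$ is a $(d,s)$-test on this set. Generate the $R$ seeds by Theorem 2 with error $e^{-\ell}$. Since $R=\operatorname{poly}(\ell)$, this uses $O(\ell\log^d\ell)$ bits. ∎

**Proof of Theorem 1.** Take $\ell=\lceil2\ln(1/\varepsilon)\rceil+C$, where $C=C(d,s)$ is a large integer.

We will twice use the following observation. On any line, a test is the indicator of a union of $O(1)$ intervals. So replacing one independent scalar input by a variable at Kolmogorov distance $\tau$ changes the expectation by $O(\tau)$.

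*Step 1: reduce to a sphere of dimension $e^{O(\ell)}$.* We construct a random matrix $M_0\in\mathbb Q^{n\times n_1}$, with $n_1\le e^{O(\ell)}$, such that $M_0\theta$ fools all $(d,s)$-tests with error $O(e^{-\ell})$. Here $\theta$ is a uniform unit vector.

If $n\le e^\ell$, let $M_0$ be the identity matrix times an $O(\ell)$-bit discretisation of $|X|$. The observation applies.

If $n>e^\ell$, choose a smooth $\chi:\mathbb R^s\to[0,1]$ that vanishes near the coordinate hyperplanes and equals 1 when all $|u_i|\ge\nu$. We can arrange that its derivatives of order $j\le12$ are $O(\nu^{-j})$. Put
$$\psi_-=\chi(p_1,\dots,p_s)\,f,\qquad\psi_+=\psi_-+1-\chi(p_1,\dots,p_s).$$
Then $\psi_-\le f\le\psi_+$, and $\mathbb E(\psi_+-\psi_-)(X)=O(e^{-\ell})$ by (2). Both functions are $(12,\Lambda)$-smooth tests with $\Lambda=\Theta(1/\nu)$. Apply Proposition 11 with $k=1$ and $T=\lceil24^{4d}\Lambda^4\rceil$. Sample the $24d$-design $M_0$ by Lemma 12. This takes $O(d\log n)+O_{d,s}(\ell)$ bits, where the first constant is absolute.

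*Step 2: pass to a conic test.* Fix $M_0$. Define $f_1(g)=f(M_0g/|g|)$, with the convention $0/|0|=0$. Each $|g|^dp_i(M_0g/|g|)$ has the form $P(g)+|g|Q(g)$, where $\deg P\le d$ and $\deg Q\le d-1$. Its sign is determined by the signs of $P$, $Q$ and $P^2-|g|^2Q^2$. The sign of $|g|^2$ detects $g=0$. So $f_1$ is a conic $(2d,3s+1)$-test on $\mathbb R^{n_1}$.

*Step 3: iterate.* Conic tests are closed under linear substitutions. Apply Proposition 13 repeatedly, with parameters $(2d,3s+1)$ and independent matrices $M_1,\dots,M_j$, until the dimension is below $\ell^{C_0}$. Each step multiplies the logarithm of the dimension by at most $3/4$, so $j=O(\log\ell)$. These steps use $O(\ell\log^{2d+1}\ell)$ bits in total.

*Step 4: the last Gaussian.* Discretise each of the remaining $\operatorname{poly}(\ell)$ Gaussian coordinates using $O(\ell)$ bits. By the observation, this costs $\operatorname{poly}(\ell)e^{-\ell}$. What remains is a $(2d,3s+1)$-test on $\operatorname{poly}(\ell)$ coordinates over the alphabet $\{0,1\}^{O(\ell)}$. Theorem 2 fools it with error $e^{-\ell}$ using $O(\ell\log^{2d}\ell)$ bits. Call the resulting rational vector $g_*$.

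The generator outputs
$$M_0\,\frac{M_1\cdots M_j\,g_*}{|M_1\cdots M_j\,g_*|}.$$
Its total error is $\operatorname{poly}(\ell)e^{-\ell}\le\varepsilon$. Its seed length is $O(d\log n)+O_{d,s}(\ell\log^{2d+1}\ell)$. In both cases of Step 1, all dimensions and bit lengths are polynomial in $n$ and $\ell$. This gives the stated running time. ∎
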